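\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\newcounter{lett}
\renewcommand{\thelett}{\Alph{lett}}
\newtheorem{theo}[lett]{Theorem}
\newtheorem{propo}[lett]{Proposition}
\newtheorem{coro}[lett]{Corollary}
\numberwithin{equation}{section}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\cO{\mathcal O}
\def\ve{\varepsilon}
\def\vf{\varphi}
\newcommand{\PU}{\operatorname{PU}}
\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\gr}{\operatorname{gr}}

\begin{document}

\title[Critical exponents of complex hyperbolic surfaces]
{On the critical exponent of geometrically finite complex hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the critical exponents of geometrically finite complex hyperbolic surfaces of infinite volume come arbitrarily close to four. Thus Corlette's gap theorem has no analogue for geometrically finite subgroups of $\PU(2,1)$.
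\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Whether a discrete group of infinite covolume can grow almost as fast as a lattice depends on the space on which it acts. For quaternionic hyperbolic spaces and the octonionic plane it cannot, by Corlette's gap theorem \cite{Corlette}. For real hyperbolic spaces it can, even if it is convex cocompact. This article concerns groups which act on the complex hyperbolic plane and are \emph{geometrically finite} \cite{Bowditch95}.

Let $X$ be the complex hyperbolic plane, with sectional curvature between $-4$ and $-1$. For a discrete subgroup $H$ of $\PU(2,1)$, denote by $\delta(H)$ the \emph{critical exponent} of $H$ and by $\lambda_0(H\backslash X)$ the \emph{bottom of the spectrum} of the Laplacian on $H\backslash X$. We have $\delta(H)\le4$, with equality for lattices. By \cite[Theorem 4.2]{Corlette},
\begin{align}\label{eps}
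	\lambda_0(H\backslash X)=
	\begin{cases}
	4 &\text{if $\delta(H)\le2$},\\
	\delta(H)(4-\delta(H)) &\text{if $\delta(H)\ge2$}.
	\end{cases}
\end{align}
A geometrically finite group of infinite covolume has $\delta(H)<4$. The issue is whether this inequality is uniform in $H$.

\subsection{Main results}

\begin{theo}\label{main}
For any $\ve>0$, there is a torsion-free and geometrically finite discrete subgroup $H$ of $\PU(2,1)$ of infinite covolume with $\delta(H)>4-\ve$.
\end{theo}

\begin{coro}\label{spec}
For any $\ve>0$, there is a geometrically finite complex hyperbolic surface $H\backslash X$ of infinite volume such that
\begin{enumerate}
\item its essential spectrum is $[4,\infty)$, and it has an eigenvalue in $(0,\ve)$;
\item the limit set of $H$ is nowhere dense, and its Hausdorff dimension in the Carnot metric lies in $(4-\ve,4)$.
\end{enumerate}
\end{coro}

All our examples lie in one non-uniform lattice $\Gamma$. It comes with an epimorphism $\Gamma\to\Delta\times\Delta$, where $\Delta$ is the fundamental group of a torus with one cone point of order two. The group $\Delta$ acts cocompactly on the real hyperbolic plane $P$. For $\Lambda\subseteq\Delta$, let $\Gamma_\Lambda\subseteq\Gamma$ be the preimage of $\Lambda\times\Lambda$. Since $\Gamma_\Lambda$ contains an infinite normal subgroup of $\Gamma$, its limit set is the whole sphere.

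A \emph{crossing} of a geodesic $\ell\colon\R\to P$ is a triple $(h,t,t')\in\Delta\times\R\times\R$ such that
\[
	h\ell(t)=\ell(t') \quad\text{and}\quad h\ell(\R)\ne\ell(\R).
\]
Stabilizers in $\Delta$ have order at most two, and therefore $t\ne t'$. Let $\Lambda$ be a finitely generated subgroup of infinite index in $\Delta$, with limit set $\partial\Lambda$. We call $\Lambda$ \emph{generic} if every geodesic $\ell$ with both ends in $\partial\Lambda$ has a crossing with $t<t'$ and a crossing with $t>t'$, each satisfying $h\ell(-\infty)\notin\partial\Lambda$.

\begin{theo}\label{union}
If $\Lambda$ is generic, then every finitely generated subgroup of $\Gamma_\Lambda$ is contained in a geometrically finite subgroup of $\Gamma_\Lambda$.
\end{theo}

Call a family of subgroups of a countable group $F$ \emph{co-amenable} if, for any finite subset of $F$ and $\ve>0$, there are a member $\Lambda$ and a unit vector in $\ell^2(\Lambda\backslash F)$ which the given subset moves by less than $\ve$.

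\begin{propo}\label{generic}
The generic subgroups form a co-amenable family in $\Delta$.
\end{propo}

\subsection{Earlier work and comments}
Corlette's theorem rests on property (T), which $\PU(n,1)$ does not have. The real hyperbolic examples, going back to Sullivan, rest on totally geodesic hypersurfaces, which do not exist in complex hyperbolic spaces. See \cite{DeyLiu} for a discussion and references.

Closest to Theorem \ref{main} is the work of Dey and Liu \cite{DeyLiu}. For $n=2,3$, they obtain finitely generated discrete subgroups of $\PU(n,1)$ with critical exponent below, but arbitrarily close to, $2n$. They do so by pulling back subgroups of a surface group under a fibration of a ball quotient. Their groups have full limit set and are geometrically infinite, as they point out. Our groups $\Gamma_\Lambda$ arise from their construction, applied to two fibrations at once. The new point is Theorem \ref{union}. It is similar in spirit to the theorem of Scott and Swarup \cite{ScottSwarup} on subgroups of fiber groups of hyperbolic three-manifolds, although the proof is different.

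Yue conjectured that a convex cocompact subgroup of $\PU(n,1)$ is a lattice or has $\delta\le2n-1$; see \cite[Introduction]{DeyLiu}. Theorem \ref{main} shows that, for $n=2$, neither this bound nor any other bound below $2n$ holds for geometrically finite groups. Our construction produces parabolic elements, so it does not decide the convex cocompact case. It also gives no information for $n\ge3$.

The configuration of elliptic curves behind $\Gamma$ is due to Hirzebruch \cite{Hirzebruch}, and its uniformization comes from Deligne and Mostow \cite{DM}. Non-positively curved branched coverings were introduced by Gromov \cite[4.4]{Gromov} and studied by Charney and Davis \cite{CharneyDavis}, Allcock \cite{Allcock}, and Panov \cite{Panov}. The passage from almost invariant vectors to small eigenvalues follows Brooks \cite{Brooks}. The essential spectrum in Corollary \ref{spec} is given by Ballmann and Polymerakis \cite{BP}.

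\subsection{Structure of the article}
Section \ref{secpre} collects facts about $\CAT(0)$ spaces. In Section \ref{seclat}, we factor $\Gamma\to\Delta\times\Delta$ into two steps. Each of them corresponds to a covering which is branched along convex and mutually orthogonal surfaces. Section \ref{secref} provides intermediate coverings which are $\CAT(0)$. In Section \ref{secfirst}, we lift $\Lambda\times\Lambda$ through the first step; genericity is used only there. The second step and the proofs of the main results are in Section \ref{secmain}. They use a statement about flat strips, which we prove in Section \ref{secstrip}. Appendix \ref{appgen} contains the proof of Proposition \ref{generic}.

\section{Preliminaries and terminology}\label{secpre}

Our reference for $\CAT(0)$ spaces is \cite{BH}. They are assumed to be complete, and geodesics have unit speed. Limits of pointed spaces are ultralimits unless specified otherwise.

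\subsection{Busemann functions}
Busemann functions are the convex $1$-Lipschitz functions for which every point is the origin of a \emph{descent ray}, a ray along which the function decreases at unit speed. If $Z_k$ is closed and convex and $d(x_k,Z_k)\to\infty$, then $d(\cdot,Z_k)-d(x_k,Z_k)$ becomes a Busemann function in the limit based at the points $x_k$.

\begin{lem}\label{half}
If a Busemann function is affine along a complete geodesic $c$, with slope in $(-1,1)$, then $c$ bounds a flat half-plane.
\end{lem}

\begin{proof}
The descent rays from the points of $c$ make a constant angle in $(0,\pi)$ with $c$. By \cite[II.9.3]{BH}, any two of them bound a flat half-strip. The union of these is a flat half-plane.
\end{proof}

\subsection{Contracting geodesics}
A geodesic is \emph{$D$-contracting} if every ball disjoint from it projects to a set of diameter at most $D$ on it. We use the following facts, in which all constants depend only on the given ones; see \cite[Section 3]{BF}, \cite[Section 2]{CharneySultan}, and \cite[Section 2]{Cordes}.
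\begin{enumerate}
\item[(C1)] A geodesic is contracting if and only if it is \emph{Morse}, that is, quasi-geodesics with ends on it have bounded Hausdorff distance from the corresponding subsegments. In particular, a quasi-isometry maps a contracting geodesic close to a contracting geodesic.
\item[(C2)] A triangle with one contracting side is slim. If two sides are contracting, then so is the third.
\end{enumerate}

\begin{lem}\label{contr}
Let $\sigma_k$ be geodesic segments in $\CAT(0)$ spaces such that $\sigma_k$ is not $k$-contracting. Then, for suitable base points on the $\sigma_k$, their limit is a complete geodesic which bounds a flat half-plane.
\end{lem}

\begin{proof}
There are $x_k,y_k$ with $d(x_k,y_k)\le d(x_k,\sigma_k)$ whose projections $x_k',y_k'$ to $\sigma_k$ satisfy $d(x_k',y_k')\to\infty$. Let $m_k$ be the midpoint of $[x_k',y_k']$. Since $d(x_k,y_k)\le d(x_k,m_k)$, we have $\angle_{m_k}(x_k,y_k)<\pi/2$. Hence one of $\angle_{m_k}(x_k,x_k')$ and $\angle_{m_k}(y_k,y_k')$ exceeds $\pi/4$, say the first. Then the convex function $d(x_k,\cdot)$ has slope in $[0,1/\sqrt2]$ on $[x_k',m_k]$. Choose subsegments whose lengths tend to infinity and on which the variation of the slope tends to zero, and apply Lemma \ref{half}.
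\end{proof}

\subsection{Quotients and branched coverings}
We use the following consequences of Armstrong's theorem \cite{Armstrong} for simplicial actions. The quotient of a simply connected complex by a group generated by elements with fixed points is simply connected. Conversely, if the quotient of a connected complex is simply connected, then the group is generated by elements with fixed points.

\begin{prop}[{\cite[4.4]{Gromov}, \cite{Allcock}}]\label{gromov}
Let $B$ be a closed convex subset of a $\CAT(0)$ space $W$. Then a connected double covering of $W\setminus B$, with one copy of $B$ glued back in, is $\CAT(0)$ in the induced length metric.
\end{prop}

\section{A lattice and its branched coverings}\label{seclat}

\subsection{Four elliptic curves}
Let $\omega=e^{2\pi i/3}$, $\cO=\Z[\omega]$, and $E=\C/\cO$. Set
\[
	V=\{z\in\C^3\mid z_1+z_2+z_3=0\},\qquad z_4=z_2-\omega z_1,\qquad A=V/(V\cap\cO^3).
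\]
Any two of $z_1,\dots,z_4$ identify $A$ with $E\times E$. Hence any two of the curves $T_k=\{z_k=0\}\subseteq A$ meet only at $0$. For $j=2,3,4$, let $O_j$ be the orbifold $A\setminus\{0\}$ with order two along $T_1,\dots,T_j$. Let $\Gamma_j$ be its fundamental group.

\begin{prop}\label{lattice}
We have $O_4=\Gamma\backslash X$, where $\Gamma=\Gamma_4$ is a lattice in $\PU(2,1)$ whose only cusp corresponds to $0\in A$.
\end{prop}

\begin{proof}
Remove $(0,0)$, $(1,1)$, $(\infty,\infty)$ from $\mathbb P^1\times\mathbb P^1$. Assign the order $6$ to the curves $x=0,1,\infty$, the order $3$ to the curves $y=0,1,\infty$, and the order $2$ to the diagonal. This is the orbifold of stable configurations for the weights $(\frac12,\frac12,\frac12,\frac13,\frac16)$, which satisfy the condition INT of \cite{DM}. By the main theorem of \cite{DM}, it is a quotient of $X$ by a lattice, and the removed points are its cusps.

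Pull it back to $E\times E$, using $E\to E/\langle\omega\rangle=\mathbb P^1$ in both factors. We get $E\times E$ without three points, with order two along $\{y=\omega^kx\}$, $k=1,2,3$, and along $\{(1-\omega)x=0\}$. The isogeny $E\times E\to A$ given by $z_k=\omega^k(y-\omega^kx)$ satisfies $z_4=(1-\omega)x$. It exhibits this orbifold as a threefold covering of $O_4$.
\end{proof}

The local fundamental group of $O_j$ at $0$ is
\[
	\Theta_j=\langle\mu_1,\dots,\mu_j\mid \text{$\mu_k^2=1$, $\mu_1\cdots\mu_j$ is central}\rangle.
\]
It injects into $\Gamma_j$. To see this, pull $O_j$ back to $V$ and forget all curves which miss $0$; this gives a retraction onto $\Theta_j$. The group $\Theta_2$ is $(\Z/2)^2$, and $\Theta_3$ is the complex reflection group $G(4,2,2)$ of order $16$. The group $\Theta_4$ is a central extension by $\Z$ of the plane crystallographic group $(2,2,2,2)$, and it contains a Heisenberg lattice with index two.

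Let $Y_j$ be the universal covering of $O_j$, completed by one point for each component of the preimage of a punctured neighborhood of $0$. We call the added points \emph{apexes}. We obtain branched coverings
\[
	Y_4\to Y_3\to Y_2\to V.
\]
The space $Y_4$ is the union of $X$ with the parabolic points of $\Gamma$, and $\Gamma_3$ acts properly and cocompactly on $Y_3$. For $j=3,4$, let $N_j$ be the kernel of $\Gamma_j\to\Gamma_{j-1}$, so that $N_j\backslash Y_j=Y_{j-1}$. It is generated by the conjugates of a meridian of $T_j$. We call them the \emph{reflections} of $N_j$, and we call their fixed point sets \emph{mirrors}.

\subsection{The product metric}
The coordinates $(z_1,-z_2)$ give $\Gamma_2=\Delta\times\Delta$ and $Y_2=P\times P$. The preimage of $T_3$ is the union of the graphs
\[
	\gr(g)=\{(y,gy)\mid y\in P\},\qquad g\in\Delta.
\]
They are convex. Two distinct graphs $\gr(g)$ and $\gr(h)$ meet only if $g^{-1}h$ is a rotation by $\pi$, and then they meet orthogonally in one apex. We write $Y_3^h$ for $Y_3$ with the length metric pulled back from $P\times P$.

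\subsection{The flat metric}\label{subflat}
Endow $V$ with the metric induced from $\C^3$. We give $Y_4$ the pulled back length metric and write $Y_3^e$ for $Y_3$ with that metric. The identity $Y_3^e\to Y_3^h$ is a quasi-isometry. A linear triangulation of $A$ with the $T_k$ as subcomplexes turns $Y_4$ and its quotients by subgroups of $\Gamma$ into piecewise Euclidean complexes with finitely many shapes.

Identify the space of complex lines in $V$ with the unit two-sphere. The lines $z_k=0$, $k\le3$, are equidistant points on the equator. The line $z_4=0$ is the north pole. It is spanned by
\[
	u=(1,\omega,\omega^2),
\]
and its orthogonal complement is spanned by $\bar u$.

Let $L\cong S^3$ be the link of an apex of $Y_3^e$. The Hopf action lifts to a free circle action on $L$ with orbits of length $8\pi$. The quotient $S$ is the $(\Z/2)^2$-covering of the unit sphere branched at the three points. It is an octahedron whose faces are hemispheres and whose edges have length $2\pi/3$. Its faces are alternately \emph{northern} and \emph{southern}. We call the orbits over the centers of the four northern faces \emph{northern circles}; they are the directions over $T_4$.

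As for the Hopf fibration, horizontal curves in $L$ project to curves of twice their length, and the holonomy along a loop enclosing area $a$ is $a/2$. Geodesics make a constant angle with the orbits, and horizontal ones project to local geodesics; see \cite[Section 3]{Panov}.

\begin{lem}\label{base}
The link $L$ is $\CAT(1)$. The northern circles are $\pi$-convex and at least $\pi/2$ apart.
\end{lem}

\begin{proof}
The one-skeleton of $S$ has girth $2\pi$, and $S$ arises from it by attaching hemispheres along circuits of length $2\pi$. Hence $S$ is $\CAT(1)$. By \cite[Theorem 1.1]{Panov}, a three-sphere link of a polyhedral K\"ahler cone with free circle action is $\CAT(1)$ if its quotient, in our scaling, is $\CAT(1)$; compare also \cite[Theorem 9.1]{CharneyDavis}.

The complex reflection $z\mapsto\omega^{-1}(z_2,z_3,z_1)$ fixes $u$ and permutes the lines $z_k=0$, $k\le3$. Each northern circle is the fixed point set of a lift of it to $L$, and is therefore $\pi$-convex. Finally, the centers of distinct northern faces are at least $\pi$ apart.
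\end{proof}

\subsection{A criterion for geometric finiteness}
The lattice $\Gamma$ is hyperbolic relative to the stabilizers of the apexes \cite{Bowditch12}. The one-skeleton of $Y_4$ arises from a coned-off Cayley graph of $\Gamma$ by finitely many equivariant attachments and removals of arcs. Hence it is a fine hyperbolic graph \cite[Section 2]{MPW}. In particular, $Y_4$ is Gromov hyperbolic.

\begin{prop}\label{crit}
Let $H\subseteq\Gamma$ and $o\in Y_4$. If the geodesics between points of $Ho$ meet only finitely many $H$-orbits of open simplices, then $H$ is geometrically finite.
\end{prop}

\begin{proof}
The edges of these simplices form a connected $H$-cocompact subgraph. It is quasi-isometrically embedded, since a geodesic of length at most one meets a bounded number of open simplices \cite[Chapter I.7]{BH}. By \cite[Theorem 1.7]{MPW}, the existence of such a subgraph means that $H$ is relatively quasiconvex. Relatively quasiconvex subgroups of geometrically finite groups are geometrically finite \cite[Corollary 1.3]{Hruska}.
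\end{proof}

\section{Reflection groups with non-positively curved quotients}\label{secref}

In this section, $(Y,N)$ is either $(Y_3^h,N_3)$ or $(Y_4,N_4)$. Let $G\subseteq N$ be a subgroup and $W=G\backslash Y$. The \emph{lines} of $W$ are the images of the mirrors of the reflections in $G$. They are the surfaces along which $Y\to W$ is branched. We say that $G$ is \emph{admissible} if it is generated by reflections and
\begin{enumerate}
\item[(A1)] $W$ is $\CAT(0)$;
\item[(A2)] for the mirror $M$ of any reflection in $G$, the map $\Stab_G(M)\backslash M\to W$ is an isometric embedding;
\item[(A3)] distinct lines meet at angles at least $\pi/2$.
\end{enumerate}
Then lines are convex, and two of them have at most one point in common, an apex. Since $W$ is simply connected, it suffices to check (A1)--(A3) locally \cite[II.4.1, II.4.14]{BH}.

For $Y=Y_4$, the local conditions say that the links of apexes are $\CAT(1)$ and that the curves in them which correspond to lines are $\pi$-convex and at least $\pi/2$ apart. For $Y=Y_3^h$, stabilizers are subgroups of $(\Z/2)^2$. Local validity of (A1) excludes the one subgroup which is not generated by reflections.

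In both cases, the local conditions pass to coverings which are branched only at apexes. Therefore:
\begin{align}\label{local}
\parbox{0.85\textwidth}{If (A1)--(A3) hold locally for a subgroup of $N$, then the reflections in this subgroup generate an admissible group.}
\end{align}
By Section \ref{seclat}, $N$ itself is admissible.

\begin{lem}\label{double}
Let $G$ be admissible.
\begin{enumerate}
\item Stabilizers in $G$ are generated by reflections. A point over exactly one line has a stabilizer of order two.
\item For any line $B$, the reflections of $G$ whose mirrors do not lie over $B$ generate an admissible group. This group contains no further reflections.
\end{enumerate}
\end{lem}

\begin{proof}
The complement of the apexes in $Y$ is simply connected. Hence so is the complement $W^\circ$ of the apexes in $W$, and $G$ is the fundamental group of the orbifold $W^\circ$ with order two along the lines. For an apex $v$, it follows that $W\setminus\{v\}$ is simply connected. By (A1), this space is homotopy equivalent to the link of $v$. Thus the link is simply connected, and the corresponding stabilizer $G_v$ is generated by reflections.

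If $v$ lies on only one line, these reflections are conjugate in $G_v$, by (A2). A discrete plane group generated by at least two rotations by $\pi$ has non-cyclic abelianization. Since distinct reflections of $\Theta_4$ have distinct images in $(2,2,2,2)$, assertion (1) follows for $Y_4$. For $Y_3^h$, it is clear.

Next we note that the link of $v$ is $S^3$ or $\R^3$. For $Y_3^h$, it is $S^3$. For $Y_4$, suppose first that $G_v$ meets the center of $\Theta_4$ non-trivially. Then the link is a simply connected Seifert manifold, hence $S^3$. Otherwise the image of $G_v$ in $(2,2,2,2)$ does not contain two independent translations. Then $G_v$ has order at most two or is infinite dihedral, and the link is a line bundle over a plane.

As $W$ is contractible, the Mayer--Vietoris sequence gives $H^2(W^\circ;\Z/2)=0$. By the Gysin sequence, a class in $H^1(W^\circ\setminus B;\Z/2)$ is non-zero on the meridian of $B$. It defines a homomorphism $G\to\Z/2$ which is non-zero on a reflection precisely if its mirror lies over $B$. The quotient $W'$ of $Y$ by the kernel is a double covering of $W$ branched along $B$. It is $\CAT(0)$ by Proposition \ref{gromov}.

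Let $B'$ be a line which meets $B$ in $v$, and consider a geodesic in $W'$ between points over $B'$. By (A3), $v$ is the point of $B$ nearest to any point of $B'$. So if the geodesic meets $B$, it consists of two segments over $B'$ ending in $v$. If it misses $B$, it projects to a geodesic of $W$, which lies in $B'$. Hence the lifts of $B'$ satisfy (A2), and two different lifts meet at the angle $\pi$. Since $W'\to W$ does not increase angles, (A3) holds as well. Now apply \eqref{local}.
\end{proof}

\begin{prop}\label{closure}
Let $R$ be a set of reflections of $N=N_j$ which is invariant under conjugation by a subgroup $F\subseteq\Gamma_j$. Then there is an admissible group $G\supseteq R$, normalized by $F$, in which every reflection is conjugate to an element of $R$.
\end{prop}

\begin{proof}
Consider the intersection of a decreasing chain of admissible groups. Stabilizers act properly on links. Hence any given ball in a link of the quotient by the intersection agrees with the corresponding ball for all sufficiently small members of the chain. The local conditions involve only curves of length at most $2\pi$ in links, so they hold for the intersection. By \eqref{local}, Zorn's lemma applies to the admissible groups which contain a given set $R'$ of reflections. By Lemma \ref{double}(2), in a minimal such group every reflection is conjugate to an element of $R'$.

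In the same way, there is a group $G$ which is minimal among the admissible groups that contain $R$ and are normalized by $F$. Let $R'$ be the set of $G$-conjugates of elements of $R$. Choose a minimal admissible group $G'$ with $R'\subseteq G'\subseteq G$. The reflections of $G'$ are then exactly the elements of $R'$. Hence $G'=\langle R'\rangle$ is normalized by $F$, and therefore $G'=G$.
\end{proof}

The case $R=\emptyset$ shows that $Y_3^h$ and $Y_4$ are $\CAT(0)$.

\section{The first branching}\label{secfirst}

In this section, $Y=Y_3^h$, $o\in Y$ is a base point, and $\Lambda\subseteq\Delta$ is generic.

\begin{prop}\label{first}
Any finitely generated subgroup $F$ of the preimage of $\Lambda\times\Lambda$ in $\Gamma_3$ lies in a subgroup $Q$ of this preimage such that
\begin{enumerate}
\item $Q$ is finitely presented;
\item for any $\ve>0$, the word length on $Q$ satisfies $|g|\le C_\ve e^{\ve d(o,go)}$;
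\item for any $D$, the $D$-contracting geodesics with ends in $Qo$ lie in a bounded neighborhood of $Qo$.
\end{enumerate}
\end{prop}

\subsection{Construction}
Choose a closed convex $\Lambda$-invariant set $K\subseteq P$ with compact quotient, and let $Z=K\times K$. We take $K$ so large that $Z$ contains the projections of paths from $o$ to its images under generators of $F$. Let $\hat Z$ be the component through $o$ of the preimage of $Z$ in $Y$. Let $F'$ be its stabilizer in the preimage of $\Lambda\times\Lambda$. Then $F\subseteq F'$, and $F'$ maps onto $\Lambda\times\Lambda$.

Since $Z$ is simply connected, $F'\cap N_3$ is generated by the set $R$ of reflections whose mirrors meet $\hat Z$. Apply Proposition \ref{closure} to $R$ and $F'$, and set
\[
	Q=GF' \quad\text{and}\quad W=G\backslash Y.
\]
Then $Q/G=\Lambda\times\Lambda$ acts on the proper $\CAT(0)$ space $W$. The image of $\hat Z$ in $W$ projects isometrically onto $Z$. Hence it is convex, and we denote it by $Z$ as well. Every line of $W$ meets $Z$. Near $Z$, the map $W\to P\times P$ is a local isometry, so a line over $\gr(g)$ contains all of the connected set $\gr(g)\cap Z$. Therefore
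\begin{align}\label{distinct}
	\text{distinct lines of $W$ lie over distinct graphs.}
\end{align}
Let $\rho$ be the distance to $Z$ on $W$, and also its lift to $Y$. The sublevels of $\rho$ in $Y$ are $Q$-cocompact.

Limits of $W$ have a simple description. Given base points in $W$, lift them to $Y$ and move them into a compact set by elements of $\Gamma_3$. Along a subsequence, the corresponding conjugates of $G$ converge elementwise to a group $G_\infty$, and the limit space is $G_\infty\backslash Y$. Each of its balls is eventually isometric to a ball of $W$, compatibly with the lines and with the translated projections to $P\times P$. In particular, its lines are convex and satisfy \eqref{distinct}.

\subsection{Flat half-planes along lines}

\begin{lem}\label{fold}
Let $\Pi$ be a flat half-plane in a limit of $W$ whose boundary lies in a line over the diagonal. Then $\Pi$ projects into $\ell\times\ell$ for a geodesic $\ell$ of $P$.

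Suppose that $\ell$ has a crossing. Then $\Pi$ projects isometrically onto one of the two halves of $\ell\times\ell$ bounded by the diagonal. For every crossing $(h,t,t')$ with $(\ell(t),\ell(t'))$ in this half, there is a line over $\gr(h)$.
\end{lem}

\begin{proof}
Let $f\colon\Pi\to P\times P$ be the projection. Preimages of graphs are locally convex and negatively curved, so they meet $\Pi$ in a locally finite union of points and intervals. On each complementary region, $f$ is locally isometric and totally geodesic. It therefore takes values in a product of two geodesics. A segment in a graph lies in only one such product. Hence all regions are mapped into the same product. This product is of the form $\ell\times\ell$, since $\partial\Pi$ lies over the diagonal.

The graphs of the elements $h\in\Delta$ which preserve $\ell$ meet $\ell\times\ell$ in straight lines, which we call walls. The reflection in such a wall is the restriction of $(y_1,y_2)\mapsto(h^{-1}y_2,hy_1)$, and this map permutes the graphs. Hence the walls cut $\ell\times\ell$ into the chambers of a discrete reflection group.

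The map $f$ can fold only along walls. So it maps each component of the complement of their preimage isometrically onto a chamber. Either $f$ is an isometry onto a half-plane, or two adjacent components have the same image.

All other graphs which meet $\ell\times\ell$ do so transversally, in the points $(\ell(t),\ell(t'))$ of crossings $(h,t,t')$. The set of these points is invariant under the reflection group. It misses the walls, because two graphs through one point differ by a rotation by $\pi$. Thus, if $\ell$ has a crossing, then every chamber contains such a point.

Let $x\in\Pi$ lie over the point of a crossing $(h,t,t')$. A small circle about $x$ projects to a loop which links $\gr(h)$ once. Hence the projection to $P\times P$ is not branched along $\gr(h)$ at $x$, that is, $x$ lies on a line over $\gr(h)$. If there were two points of $\Pi$ over the same crossing, they would lie on the same line, by \eqref{distinct}. So would the segment between them, which contradicts transversality. Hence no two components have the same image.
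\end{proof}

\begin{lem}\label{tits}
Let $\beta$ be a ray in a line $B$ which starts in $Z$, but is not contained in $Z$. Then the Tits angle between $\beta$ and any ray $\zeta$ in $Z$ is at least $\pi/2$.
\end{lem}

\begin{proof}
Suppose that the Tits angle is $\alpha<\pi/2$. We have $\alpha>0$, since otherwise the convex function $\rho\circ\beta$ would be bounded and hence zero. Let $B$ lie over $\gr(g)$, and let $(g^{-1}y(t),y(t))$ be the projection of $\beta(t)$. Write $\zeta(t)=(\zeta_1(a_1t),\zeta_2(a_2t))$ with $a_i\ge0$. The argument is symmetric in the two factors, so we assume that $a_2\ge a_1$. Set $\xi=\zeta_2(\infty)\in\partial\Lambda$.

\emph{Step 1: $y(t)$ tends to $\xi$ at linear speed.}
The Busemann function $b$ of $\zeta$ on $W$ is convex along $\beta$, and its slope tends to $-\cos\alpha$. It dominates the pull back of the Busemann function $a_1b_1+a_2b_2$ of $\zeta$ on $P\times P$. Hence
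\[
	a_1b_1(g^{-1}y(t))+a_2b_2(y(t))\le C-t\cos\alpha.
\]
Either $b_1\circ g^{-1}-b_2$ is constant, or $b_1\circ g^{-1}+b_2$ is bounded from below. Since $a_2\ge a_1$, we get $b_2(y(t))\le C'-ct$ with $c>0$ in both cases.

\emph{Step 2: $\xi\notin g\,\partial\Lambda$.}
Otherwise there is a ray $\beta'$ in $B\cap Z$ from $\beta(0)$ whose second component tends to $\xi$. The cosine of its Tits angle with $\zeta$ is at least $(a_2-a_1)/\sqrt2\ge0$. Hence the Tits angle between $\beta$ and $\beta'$ is less than $\pi$. Now $B$ is a simply connected branched covering of $\gr(g)$, so it is $\CAT(-1/2)$. It follows that $\beta=\beta'\subseteq Z$, a contradiction.

\emph{Step 3: choice of base points.}
By Lemma \ref{half}, applied to the limit of $b$, every limit of $\beta$ at times $t_k\to\infty$ bounds a flat half-plane. By Lemma \ref{fold}, the corresponding limit of $y$ moves in a single geodesic.

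Extend $\zeta_2$ to a complete geodesic $\ell_0$, and let $\ell_0(\vf(t))$ be the projection of $y(t)$ to it. By Step 1, $\vf(t)\ge ct-C'$. So there are $t_k\to\infty$ with
\[
	\vf(t_k+s)\ge\vf(t_k)+cs/2 \quad\text{for all $s\ge0$}.
\]
The projection to $\ell_0$ contracts exponentially with the distance, and therefore $d(y(t_k),\ell_0)$ is bounded. In the limit, $y$ moves in a geodesic, and its projection to the limit of $\ell_0$ tends to $+\infty$. Hence its distance to the limit of $\ell_0$ tends to zero. Replacing $t_k$ by $t_k+s_k$, where $s_k\to\infty$ slowly, we achieve that $d(y(t_k+s),\ell_0)\to0$ for every $s$.

\emph{Step 4: conclusion.}
Choose $g_k\in\Lambda$ such that $g_ky(t_k)$ is bounded. Pass to a limit, using lifts to $\Gamma_3$ of the elements $(g_kg,g_k)$. They move $\gr(g)$ to the diagonal and $Z$ to $g_kgK\times K$. The geodesics $g_k\ell_0$ converge to a geodesic $\ell\subseteq K$. By Step 3, this is the geodesic of Lemma \ref{fold}. By Step 2, the projection of $gK$ to $\ell_0$ is bounded from above, so the sets $g_kgK$ converge to the point $\ell(-\infty)$.

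Suppose that the limit space has a line over $\gr(h)$. Since all lines of $W$ meet $Z$, we then have $hg_kgK\cap K\ne\emptyset$ for large $k$. Hence $h\ell(-\infty)\in\partial\Lambda$. Now $\ell$ has a crossing, because $\Lambda$ is generic. By Lemma \ref{fold}, we get $h\ell(-\infty)\in\partial\Lambda$ for all crossings with $t<t'$ or for all crossings with $t>t'$. This contradicts genericity.
\end{proof}

\subsection{Asymptotic convexity}
The function $\rho$ is convex on $W$, but in general not on $Y$. We show that the defect vanishes at infinity.

\begin{lem}\label{tangent}
Given $s,\ve>0$, there is an $r$ with the following property. If $p$ lies on a line $B$ and $\rho(p)\ge r$, then the shortest geodesic from $p$ to $Z$ stays within $\ve$ of $B$ up to time $s$.
\end{lem}

\begin{proof}
Suppose that this fails for points $p_k\in B_k$ with $r_k=\rho(p_k)\to\infty$. Let $p_k'$ and $q_k$ be the projections of $p_k$ to $Z$ and to $B_k\cap Z$. The distance to $B_k$ is convex, and therefore $l_k=d(p_k',q_k)\ge\ve r_k/s$. Since $d(p_k,q_k)^2\ge r_k^2+l_k^2$, the comparison angle at $q_k$ between $p_k$ and $p_k'$ has cosine at least
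\[
	l_k/d(p_k,q_k)\ge\ve/(\ve+s).
\]
Using the action of $\Lambda\times\Lambda$, we may assume that $B_k=B$ and that $q_k$ converges. Then $[q_k,p_k]$ and $[q_k,p_k']$ subconverge to rays $\beta\subseteq B$ and $\zeta\subseteq Z$ at Tits angle less than $\pi/2$. Moreover, $d(\beta(t),B\cap Z)=t$. This contradicts Lemma \ref{tits}.
\end{proof}

\begin{lem}\label{buse}
Let $x_k\in Y$ with $\rho(x_k)\to\infty$, and let $g_k\in\Gamma_3$ be such that $g_kx_k$ is bounded. Then every limit $b$ of the functions $\rho\circ g_k^{-1}-\rho(x_k)$ is a Busemann function on $Y$.
\end{lem}

\begin{proof}
The function $b$ is the lift of a Busemann function on the limit space $G_\infty\backslash Y$. Hence it is $1$-Lipschitz and has descent rays, and only convexity is in question. By Lemma \ref{tangent}, the descent ray from a point of a line stays in that line. In particular, the lines of the limit space are disjoint, and stabilizers in $G_\infty$ have order at most two.

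Along a geodesic $c$ of $Y$, the function $b$ is convex on intervals which miss the mirrors of $G_\infty$ and on intervals which lie in such a mirror. Suppose that $c(t)$ lies on one of these mirrors. The descent ray from $c(t)$ is fixed by the reflection. So its angles $\theta_\pm$ with the two directions of $c$ are the same in $Y$ as in the quotient. The left and right derivatives of $b\circ c$ at $t$ are $\cos\theta_-$ and $-\cos\theta_+$. Since $\theta_-+\theta_+\ge\pi$, the first does not exceed the second.
\end{proof}

\begin{proof}[Proof of Proposition \ref{first}]
For $r>0$ and $x\in Y$, move $x$ along a shortest path to $\{\rho=0\}$ by the distance $\min\{1,(\rho(x)-r)_+\}$. Call the result $\Phi(x)$. Let $0<\ve<1/4$. We claim that, for all sufficiently large $r$ and whenever $d(x,y)\le3$,
\begin{align}\label{push}
	d(\Phi x,\Phi y)\le d(x,y)+\ve,
	\qquad
	\max_{[x,y]}\rho\le\max\{\rho(x),\rho(y),r\}+\ve.
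\end{align}
Indeed, for a sequence of counterexamples with $r\to\infty$, Lemma \ref{buse} applies. In the limit, $\rho$ becomes a Busemann function $b$. The map $\Phi$ becomes the time one map of the gradient flow of $b$ or of a convex function $\max\{b,\text{const}\}$. Both inequalities then hold with $\ve=0$, a contradiction.

Take a path of length $l\ge1$ with ends in $\{\rho\le r\}$. Subdivide it into pieces of length between $1$ and $2$, apply $\Phi$ to the subdivision points, and join the images by geodesics. By \eqref{push}, the length grows at most by the factor $1+\ve$. The maximum of $\rho$ drops by at least $1/2$, as long as it exceeds $r+1$. After at most $2l$ steps, we get a path in $\{\rho\le r+1\}$ with the same ends and of length at most $le^{2\ve l}$. Since $Q$ acts properly and cocompactly on $\{\rho\le r+1\}$, it is finitely generated and (2) holds.

Next, fill a loop in $\{\rho\le r\}$ by a disc. Triangulate the disc with mesh at most one, apply $\Phi$ to the vertices, and fill in the triangles by geodesic cones. Again the maximum of $\rho$ drops by at least $1/2$, as long as it exceeds $r+1$. Iterating, we contract the loop in $\{\rho\le r+3\}$. Hence $Q$ is coarsely simply connected, which is (1).

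Suppose that (3) fails. Take a limit of $D$-contracting geodesics, based at points where $\rho$ is maximal on them and tends to infinity. We get a complete contracting geodesic along which a Busemann function is bounded from above, hence constant. By Lemma \ref{half}, it bounds a flat half-plane, which is absurd.
\end{proof}

\section{The main results}\label{secmain}

From now on, we use the flat metrics. The following statement is proved in Section \ref{secstrip}. It applies in particular to $N_4\backslash Y_4=Y_3^e$.

\begin{prop}\label{lines}
Let $G\subseteq N_4$ be admissible. Then the geodesics in the lines of $G\backslash Y_4$ are uniformly contracting. For any $r$, the set of points of a line within distance $r$ of another line has uniformly bounded diameter.
\end{prop}

Let $\Lambda$ be generic and $F\subseteq\Gamma_\Lambda$ be finitely generated. Choose $Q$ as in Proposition \ref{first}, containing the image of $F$ in $\Gamma_3$. Adding finitely many generators to $F$, we may assume that $F$ maps onto $Q$.

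Since $Q$ is finitely presented, $F\cap N_4$ is the normal closure in $F$ of finitely many elements. Write them as products of reflections, and let $R$ be the set of $F$-conjugates of these finitely many reflections. Let $G$ be given by Proposition \ref{closure}, and set
\[
	H=GF\subseteq\Gamma_\Lambda \quad\text{and}\quad W=G\backslash Y_4.
\]
Then $H\cap N_4=G$. Hence $Q=H/G$ acts on $W$, and the $1$-Lipschitz projection $W\to Y_3^e$ is equivariant. There are finitely many $Q$-orbits of lines in $W$.

Fix a point $o\in Y_4$ which is not an apex. Let $Z\subseteq W$ be a finite union of $Q$-orbits which contains the image of $o$ and meets every line. Bounded subsets of $Z$ are finite. The \emph{depth} of a point of $W$, or of a lift of it to $Y_4$, is its distance to $Z$.

\begin{lem}\label{isolated}
For any $r$, the points of $W$ within distance $r$ of two distinct lines have bounded depth.
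\end{lem}

\begin{proof}
Let $p\in B$ and $p'\in B'$, where $B\ne B'$ and $d(p,p')\le2r$. Choose $q\in B\cap Z$ and $q'\in B'\cap Z$. All constants below depend only on $r$. By Proposition \ref{lines} and (C2), the quadrilateral $qpp'q'$ is slim and $[q,q']$ is contracting. Since $[p,q]$ stays close to $B'$ only for a bounded time, $[q,q']$ passes close to $p$.

The images of $q,p$ in $Y_3^e$ lie on one line, and so do those of $q',p'$. Hence the geodesic between the images of $q$ and $q'$ is contracting in $Y_3^e$. By (C1), the same holds in $Y_3^h$. By Proposition \ref{first}(3), the latter geodesic stays near an orbit of $Q$.

We obtain $g_0,\dots,g_n\in Q$, with the $g_i^{-1}g_{i+1}$ in a fixed finite set, which trace out a quasi-geodesic in $Y_3$. We may choose $g_0$ and $g_n$ such that, for a fixed $z\in Z$, the points $g_0z$ and $g_nz$ are close to $q$ and $q'$ in $W$. As $W\to Y_3^e$ is $1$-Lipschitz, the $g_iz$ form a quasi-geodesic in $W$ as well. By (C1), it passes close to $p$.
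\end{proof}

\begin{lem}\label{deep}
There is an $r_0$ such that the geodesics of $W$ which stay at depth at least $r_0$ are uniformly contracting.
\end{lem}

\begin{proof}
Otherwise Lemma \ref{contr} yields a flat half-plane in a limit of $W$, based at points whose depth tends to infinity. By Lemma \ref{isolated}, the limit contains at most one line. Geodesics in this line are uniformly contracting, so the half-plane has points arbitrarily far from it. Thus there are arbitrarily large flat discs in limits of balls of $W$ which miss all lines. By Lemma \ref{double}(1), such balls lift isometrically to $Y_4$. This contradicts the hyperbolicity of $Y_4$.
\end{proof}

\begin{lem}\label{qcw}
The geodesics of $W$ with ends in $Z$ have bounded depth.
\end{lem}

\begin{proof}
Let $p$ be a deepest point on such a geodesic, and let $r$ be its depth. Follow the geodesic from $p$ in both directions for time $2r$ or until it ends, and then go to a nearest point of $Z$. The two points of $Z$ which we reach are at most $6r$ apart. By Proposition \ref{first}(2), they can be joined by a path of bounded depth and of length at most $C_\ve e^{\ve r}$.

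Let $r$ be large and $U$ be the closed ball of radius $r/2$ about $p$. Project the resulting detour to $U$. We get a path in $\partial U$ of length at most $6r+C_\ve e^{\ve r}$ which joins the ends of a geodesic through $p$. By Lemma \ref{deep} and (C2), triangles in $U$ are uniformly slim. Hence the length is at least $e^{cr}$ for a fixed $c>0$ \cite[III.H.1.6]{BH}. Choosing $\ve<c$, we get a bound on $r$.
\end{proof}

Let $\mathcal H\subseteq Y_4$ be the union of the geodesics between points of $Ho$.

\begin{lem}\label{qcy}
The points of $\mathcal H$ have bounded depth.
\end{lem}

\begin{proof}
Let $\gamma$ be a geodesic with ends in $Ho$. Away from the lines, $Y_4\to W$ is a local isometry. So the image of $\gamma$ consists of points on lines and of geodesic segments whose ends lie on lines or in $Z$. Join the ends of such a segment to $Z$ within the respective lines. By Proposition \ref{lines}, (C2), and Lemma \ref{qcw}, the segment lies within a fixed distance $C$ of the union of $Z$ and the lines.

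Fix a large $r$, and consider a subarc $\gamma'$ of $\gamma$ of depth at least $r$ whose ends have depth $r$. By Lemma \ref{isolated}, its image stays within $C$ of a single line $B$, and the shortest segments from its points to $B$ meet no other line. These segments lift to a continuous family starting on $\gamma'$. By Lemma \ref{double}(1), their ends have stabilizers of order two. Hence these ends all lie on one mirror $M$.

Let $\sigma\subseteq M$ be the geodesic between the first and the last of these ends. Its Hausdorff distance from $\gamma'$ is at most $C$. In particular, the stabilizers in $G$ along $\sigma$ have order two and fix $\sigma$. So $\sigma$ projects to a local geodesic of $W$, hence to a geodesic. The ends of the latter have depth at most $r+C$. By Lemma \ref{qcw} and the convexity of the metric, $\sigma$ has bounded depth. The same follows for $\gamma'$.
\end{proof}

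Since $Y_4$ is not locally compact, we also have to control $\mathcal H$ at the apexes. We endow links with their length metrics, which are proper. Angle comparison gives:
\begin{align}\label{visual}
\parbox{0.85\textwidth}{If a geodesic misses an apex $v$, then the directions from $v$ to its points form a path of length at most $\pi$ in the link of $v$.}
\end{align}

\begin{lem}\label{direc}
For any apex $\tilde v$ of $Y_4$, the set of directions from $\tilde v$ to $\mathcal H$ is bounded modulo the stabilizer of $\tilde v$ in $G$.
\end{lem}

\begin{proof}
Let $v$ be the image of $\tilde v$ in $W$. By Lemma \ref{qcw}, the geodesics from $v$ to $Z$ have depth at most some $C$. If such a geodesic has length at least $2C$, it makes an angle less than $\pi/2$ with the geodesic from $v$ to one of the finitely many points of $Z$ within distance $3C$. Hence the directions from $v$ to $Z$ form a bounded set. Lines are convex and meet $Z$. By \eqref{visual}, the directions to the lines which miss $v$ also form a bounded set.

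Consider a geodesic from $\tilde v$ to a point of $Ho$. Let $y$ be its first point over a line which misses $v$, or its end if there is no such point. We claim that $[\tilde v,y]$ projects to a geodesic. Suppose that this holds for $[\tilde v,x]$, where $x$ is an interior point. The image of $x$ lies on at most one line, since two lines through $v$ do not meet again. If it lies on none, the projection is a local isometry at $x$. If it lies on a line, then this line contains the image of $[\tilde v,x]$. In that case the stabilizer of $x$ has order two and fixes the final part of $[\tilde v,x]$. In both cases, the projection continues as a geodesic beyond $x$. The claim follows.

Thus the directions from $\tilde v$ to $Ho$ project to a bounded set in the link of $v$. Finally, any point of $\mathcal H\setminus\{\tilde v\}$ is joined to $Ho$ by a geodesic which misses $\tilde v$, and \eqref{visual} applies.
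\end{proof}

\begin{proof}[Proof of Theorem \ref{union}]
We show that $H$ satisfies the assumption of Proposition \ref{crit}. Let $y$ be $o$ or an apex, and let $r\ge0$. We claim that the points of $\mathcal H$ within distance $r$ of $y$ lie in finitely many $H$-orbits of simplices. By Lemma \ref{qcy}, the case $y=o$ suffices.

Let $x$ be such a point. By Lemma \ref{direc}, we may assume that the initial direction of $[y,x]$ lies in a fixed compact set. Away from the apexes, $Y_4$ is locally finite. By \eqref{visual}, a passage near an apex changes the direction seen from it by at most $\pi$. Hence the part of $[y,x]$ up to the next apex lies in a finite subcomplex which depends only on $y$ and $r$.

So $x$ lies in this subcomplex or within $r-\ve_0$ of one of its apexes. Here $\ve_0>0$ is a lower bound for the distances of apexes from each other and from $o$. The claim follows by induction on $\lfloor r/\ve_0\rfloor$.
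\end{proof}

Co-amenability is transitive, by induction of representations in stages: if each member of a co-amenable family is replaced by a co-amenable family of its subgroups, the result is again co-amenable. A family is co-amenable if every finitely generated subgroup lies in one of its members.

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{generic}, the groups $\Lambda\times\Lambda$ with generic $\Lambda$ form a co-amenable family in $\Delta\times\Delta$. Hence the $\Gamma_\Lambda$ form a co-amenable family in $\Gamma$. By Theorem \ref{union}, so do the geometrically finite subgroups $H$ of infinite index.

Since $\Gamma\backslash X$ has finite volume, it carries a compactly supported smooth function $\psi$ with arbitrarily small Rayleigh quotient. Choose $\chi\in C_c^\infty(X)$ such that $\sum_{g\in\Gamma}\chi\circ g^{-1}=1$ over the support of $\psi$. For a unit vector $\vf\in\ell^2(H\backslash\Gamma)$, set
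\[
	f=\psi\sum_{g\in\Gamma}\vf(Hg)\,\chi\circ g^{-1}.
\]
Consider the $g$-translate of a compact fundamental set over the support of $\psi$. There $f$ differs from $\vf(Hg)\psi$ in the $C^1$-norm by at most $C\sum_s|\vf(Hgs)-\vf(Hg)|$, where $s$ runs over a fixed finite subset of $\Gamma$. If $\vf$ is sufficiently invariant, the Rayleigh quotient of $f$ on $H\backslash X$ is therefore close to that of $\psi$.

Thus $\lambda_0(H\backslash X)$ can be made arbitrarily small, and \eqref{eps} gives the assertion about $\delta(H)$. Finally, intersect $H$ with a torsion-free subgroup of finite index in $\Gamma$. This affects neither $\delta(H)$ nor geometric finiteness.
\end{proof}

\begin{proof}[Proof of Corollary \ref{spec}]
Let $H$ be as in Theorem \ref{main}. By \cite[Corollary E]{BP}, the essential spectrum of a geometrically finite quotient of $X$ of infinite volume equals the spectrum $[4,\infty)$ of $X$. Hence $\lambda_0(H\backslash X)$ is an eigenvalue. It is positive since the volume is infinite. By \eqref{eps}, $\delta(H)<4$. For geometrically finite groups, $\delta(H)$ is the Hausdorff dimension of the limit set in the Carnot metric \cite{CorletteIozzi}. In particular, the limit set is not the whole sphere, so it is nowhere dense.
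\end{proof}

\section{Flat strips along lines}\label{secstrip}

In this section, we prove Proposition \ref{lines}. Let $W$ be $G\backslash Y_4$, with $G$ admissible, or a limit of this space for a sequence of base points. There are only finitely many shapes of simplices. Hence a limit is again a piecewise Euclidean $\CAT(0)$ complex which covers $Y_3^e$, with branching only over $T_4$. Its lines are the limits of lines. Each of them lies over a single line of $Y_3^e$, and two of them share at most one point. The links of apexes cover $L$, with branching only over the northern circles. Let $\Psi\colon W\to V$ be the projection.

Let $c$ be a geodesic or a ray in $W$ over $T_4$. Suppose that $c$ bounds a flat strip, with coordinates $(s,t)$ and $c=\{t=0\}$, which leaves the preimage of $T_4$ orthogonally. Near a part of $c$ without apexes,
\begin{align}\label{affine}
	\Psi(s,t)=p+sau+tb\bar u \quad\text{with}\quad |a|=|b|=1/\sqrt3.
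\end{align}
At an apex on $c$, the strip defines a horizontal geodesic of length $\pi$ in the link, its \emph{half-turn}. The projection of the half-turn to the octahedron $S$ has length $2\pi$. It begins and ends with a radius of a northern face.

Call the half-turn \emph{folded} if both radii end in vertices of $S$, and \emph{straight} otherwise. In the straight case, the middle part of the projection is a diameter of a southern face. Then the half-turn projects to half of a great circle in $V$, so that $a$ and $b$ do not change at the apex. Moreover, the two northern faces are distinct, because edges are shorter than $\pi$. Therefore:
\begin{align}\label{change}
	\text{if $c$ lies in a line, then none of its half-turns is straight.}
\end{align}
After a folded half-turn, $au+b\bar u$ lies in a line $z_k=0$ with $k\le3$, that is, $a=-\omega^{k-1}b$. Before a folded half-turn, the same holds for $-au+b\bar u$, that is, $a=\omega^{j-1}b$ for some $j$. Since $-1$ is not a power of $\omega$, these conditions are incompatible. Therefore:
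\begin{align}\label{once}
	\text{at most one half-turn of the strip along $c$ is folded.}
\end{align}

\begin{lem}\label{strip}
There is a constant $w_0$ with the following property. Let $\R\times[0,w]$, $w>0$, be a flat strip in $W$ whose lower boundary lies in a line, and which leaves this line orthogonally. Then $w\le w_0$, and the upper boundary is not contained in a line.
\end{lem}

\begin{proof}
By \eqref{change} and \eqref{once}, we may assume that the lower boundary has no apex with $s\ge0$. Let $\Psi_0$ be the affine map \eqref{affine} for this part. After a lattice translation, $p=p_0u$ with $p_0\in\C$. Then
\[
	f_k:=\omega^{1-k}z_k\circ\Psi_0=p_0+sa+t\omega^{k-1}b,\qquad k=1,2,3.
\]
The function $z_4\circ\Psi_0$ depends only on $t$. Let $t_1\le\infty$ be the least $t>0$ at which it lies in $\cO$. Set $t_*=\min\{w,t_1\}$ and $U=\{0<t<t_*,\ s>t\}$.

\emph{Step 1: the $f_k$ omit $\cO$ on $U$.}
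If $f_k$ has rank one, then its values on $U$ are values on the lower boundary with $s>0$, and these are not in $\cO$. Otherwise $f_k$ is injective. So only a discrete subset of $U$ is mapped by $\Psi_0$ to the preimage of the curves $T_k$. Off this preimage, $\Psi$ is a local isometry. By continuation, $\Psi=\Psi_0$ on $U$.

Suppose that $f_k(x)\in\cO$ for some $x\in U$. Then $x$ is not an apex, and a small circle about $x$ projects to a loop which links a component of the preimage of $T_k$ once. This is impossible, since $\Psi$ is branched of order two there.

\emph{Step 2: $t_*\le w_0$.}
At least two of the $f_k$ have rank two, so a half-strip in the direction $a$ misses $\cO$. Hence $a$ is a lattice direction. Let $\kappa\colon\C\to\R$ be real linear with $\kappa(a)=0$ and $\kappa(\cO)=\Z$. For $0\le t<t_*$, the numbers
\[
	\kappa_k(t)=\kappa(p_0)+t\kappa(\omega^{k-1}b)
\]
are not integers. So they lie in a common interval $(m,m+1)$ with $m\in\Z$. Their three slopes add up to zero. Since $\|\kappa\|\ge1$, the largest absolute value of a slope is at least $1/2$. Hence $t_*\le w_0:=2$. If $w<t_1$, the upper boundary does not lie over $T_4$, and we are done.

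\emph{Step 3: the geodesic at height $t_1$.}
Let $t_1\le w$. At height $t_1$, the $f_k$ are congruent modulo $\cO$. Thus the $\kappa_k(t_1)\in[m,m+1]$ are congruent modulo $\Z$. They are not all equal, so they are integers. Hence the ray $c'=\{t=t_1,\ s>t_1\}$ lies over $T_4$ and contains infinitely many apexes. The strip meets the preimage of $T_4$ orthogonally along $c'$. By \eqref{change} and \eqref{once}, $c'$ is not contained in a line. It remains to exclude $w>t_1$.

\emph{Step 4: the strip ends at height $t_1$.}
Suppose that $w>t_1$. Vertical geodesics arrive at the preimage of $T_4$ orthogonally, so they also leave it orthogonally. By \eqref{once}, there is an apex on $c'$ at which the lower and upper half-turns $\eta_-$ and $\eta_+$ are both straight. They join the same points $x,y$ of the link, and they make the angle $\pi$ at $x$.

Their projections to $S$ join the centers of the same two northern faces. These faces have exactly one common vertex. Let $\gamma$ be the geodesic of length $\pi$ between the centers through this vertex. Together with $\gamma$, the projection of $\eta_\pm$ bounds a region which consists of half of a southern face and of two sectors of northern faces. The sectors have angles $\theta_\pm$ and $\pi-\theta_\pm$, where $0<\theta_\pm\le2\pi/3$. So the region has area $2\pi$.

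Deform the projection of $\eta_\pm$ across this region to $\gamma$, and lift the deformation horizontally, starting at $x$. We get a geodesic $\gamma_\pm$ of length $\pi/2$ from $x$ to a point $y_\pm$. This point lies on the Hopf orbit of $y$, at distance $\pi$ from $y$ along the orbit. The direction of the displacement depends only on the side of $\gamma$ on which the region lies.

Both $\gamma_+$ and $\gamma_-$ project to the same horizontal lift of $\gamma$ in $L$. Hence $y_+$ and $y_-$ have the same image in $L$. Since orbits in $L$ have length $8\pi$, we conclude that $y_+=y_-$ and that the two regions lie on the same side of $\gamma$. As the link is $\CAT(1)$, we get $\gamma_+=\gamma_-$. But then the angle between $\eta_+$ and $\eta_-$ at $x$ is $|\theta_+-\theta_-|<\pi$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lines}]
Suppose that the first assertion fails. By Lemma \ref{contr}, a geodesic in a line $B$ of a limit space bounds a flat half-plane. This half-plane is not contained in $B$, since every sufficiently large ball of $B$ contains a cone point of angle at least $8\pi$. By convexity, the half-plane contains parallels to its boundary which are arbitrarily far from $B$. Such a parallel and its projection to $B$ bound a flat strip orthogonal to $B$. This contradicts Lemma \ref{strip}.

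Suppose that the second assertion fails. Then a limit space has distinct lines $B,B'$ and a complete geodesic in $B'$ at bounded, hence constant, distance from $B$. The distance is positive, since $B\cap B'$ is at most a point. The geodesic and its projection to $B$ again bound a strip which is excluded by Lemma \ref{strip}.
\end{proof}

\appendix

\section{Generic subgroups}\label{appgen}

We prove Proposition \ref{generic} with the deletion method of probabilistic combinatorics. For a subgroup $F\subseteq\Delta$, let $C(F)\subseteq P$ be the convex hull of its limit set.

\begin{lem}\label{cut}
Let $F\subseteq\Delta$ be a non-abelian free group of finite rank. Let $\mathcal B_n$ be families of compact subsets of $C(F)$, and let $e_n\to\infty$. Assume that
\begin{enumerate}
\item each member of $\mathcal B_n$ contains $e_n$ points of mutual distance at least one;
\item there is a list of $\exp(o(e_n))$ members of $\mathcal B_n$ such that every member is within Hausdorff distance one of an $F$-translate of a listed one.
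\end{enumerate}
Consider the finitely generated subgroups $\Lambda\subseteq F$ such that, for some $n$, no member of $\mathcal B_n$ lies in $C(\Lambda)$. They form a co-amenable family in $F$.
\end{lem}

\begin{proof}
Cut $F\backslash C(F)$ along disjoint geodesic arcs into a disc. We get a tiling of $C(F)$ by compact tiles whose adjacency graph is a Cayley tree of $F$. By (1), members of $\mathcal B_n$ meet at least $ce_n$ tiles, for a fixed $c>0$.

Given $\eta>0$, fix $n$ such that the length of the list times $(1-\eta)^{ce_n}$ is less than $\eta$. Choose a normal subgroup $F'\subseteq F$ of finite index $m$ such that the tiles met by any one listed member are distinct modulo $F'$. Select each of the $m$ orbits of tiles under $F'$ independently with probability $\eta$.

The expected number of selected orbits is $\eta m$. The expected number, modulo $F'$, of translates of listed members which meet no selected tile is less than $\eta m$. For each of these, select one more orbit of tiles which it meets. For some outcome, at most $2\eta m$ orbits are now selected, and every translate of a listed member meets a selected tile.

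Remove all tiles within distance two of a selected one. At most $C\eta m$ orbits are removed, where $C$ depends only on the tiling. Every member of $\mathcal B_n$ has a point which lies in no remaining tile.

In the adjacency graph of the remaining tiles modulo $F'$, some component has at most $C'\eta$ outgoing edges per vertex. Lift it to a subtree, and let $\Lambda\subseteq F'$ be the stabilizer of this subtree. Then $\Lambda$ is finitely generated. The component embeds in the Schreier graph of $\Lambda\backslash F$, and its normalized characteristic function is almost invariant for small $\eta$. The tiles of the subtree form a convex $\Lambda$-invariant set. This set contains $C(\Lambda)$, but no member of $\mathcal B_n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{generic}]
A closed surface group of finite index in $\Delta$ maps onto $\Z$, and the finitely generated subgroups of the kernel are free. Hence the free subgroups of finite rank form a co-amenable family in $\Delta$. They have infinite index. We refine this family twice, using transitivity. Abelian members can be discarded at each stage, since $\Delta$ is not amenable.

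Let $F$ be a member. Let $\mathcal B_n$ consist of the segments of length $n$ of those geodesics in $C(F)$ which have no crossing. Such geodesics are simple in $F\backslash P$. By Birman and Series \cite{BirmanSeries}, the number of words of length $n$ which occur in the cutting sequences of simple geodesics grows polynomially in $n$. So Lemma \ref{cut} applies with $e_n=n$. We may therefore assume that every geodesic in $C(F)$ has a crossing.

By compactness, there are then $l,\theta>0$ such that every geodesic $\ell$ in $C(F)$ has a crossing with $t,t'\in[0,l]$ and with angle in $[\theta,\pi-\theta]$. We may prescribe the sign of $t'-t$, since $(h^{-1},t',t)$ is a crossing as well. Fix a large $l'$. Choose such crossings $(h_j,t_j,t_j')$ of $\ell$ with parameters in $[jl',jl'+l]$, for $1\le j\le n$. Call
\[
	\bigcup_{j=1}^n h_j\ell([t_j-n,t_j])
\]
an \emph{$n$-comb}. Its $n$ segments leave $\ell$ at angles at least $\theta$, at points which are far apart. Hence their mutual distances are at least one, and the comb contains $n^2$ points of mutual distance at least one.

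Up to $F$ and up to an error of $1/4$, there are $e^{O(n)}$ possibilities for the restriction of $\ell$ to $[-n,(n+1)l']$. Given one of them, there are boundedly many possibilities for each $h_j$ and, up to the same error, for each $t_j$. So Lemma \ref{cut} applies, with $e_n=n^2$, to the family of $n$-combs contained in $C(F)$.

Suppose that a finitely generated subgroup $\Lambda\subseteq F$ is not generic. Then there are a geodesic $\ell$ in $C(\Lambda)$ and a sign of $t'-t$ such that $h\ell(-\infty)\in\partial\Lambda$ for all crossings of $\ell$ with this sign. By convexity, $C(\Lambda)$ contains an $n$-comb for every $n$. Hence the subgroups provided by Lemma \ref{cut} are generic.
\end{proof}

\end{document}
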